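\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\st}{\leq_{\mathrm{st}}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\title{Localization of random antichains and height functions\\ in low dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
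The asymptotic solution of Dedekind's problem rests on the fact that a typical antichain stays close to one level. In the hypergrid $[t]^n$, the existing methods detect this only when $n$ is large. We show that it already happens for $n=4$. For every $n\geq 4$, every $K$, and all sufficiently large $t$, a uniformly random antichain in the $2K+1$ middle levels of $[t]^n$ has expected density at most $Ce^{-cr}$ at distance $r$ from the middle, where $C,c>0$ depend only on $n$. Moreover, uniformly random partitions of dimension at least three have an infinite-volume state with bounded fluctuations, in contrast to plane partitions.

The same argument shows that, for every $d\geq 3$, a uniformly random graph homomorphism from a domain in $\Z^d$ to $\Z$ with zero boundary values has bounded variance, and uniformly random proper $3$-colorings of $\Z^d$ have long-range order. Both statements were previously known only for large $d$. Our main tool is an infrared bound which requires only reflection positivity in hyperplanes through lattice points, and which therefore applies to hard constraints.
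\end{abstract}

\section{Introduction}

\subsection{Dedekind's problem and typical antichains}

Let $[t]=\{0,\dots,t-1\}$, and order the \emph{hypergrid} $[t]^n$ coordinate-wise. Put $\rk(x)=x(1)+\dots+x(n)$, and let $L(j)$ be the set of elements of rank $j$. The largest of these levels is $L(m)$ with $m=\lfloor (t-1)n/2\rfloor$, and its size $\alpha(t,n)$ is the width of $[t]^n$. Dedekind's problem asks for the number $A(t,n)$ of antichains in $[t]^n$, originally in the Boolean case $t=2$.

The subsets of $L(m)$ give $A(t,n)\geq 2^{\alpha(t,n)}$, and the guiding principle of the subject is that a typical antichain resembles a subset of one central level. For $t=2$ this principle underlies the asymptotic formula of Korshunov \cite{korshunov} and its proof by Sapozhenko \cite{sapozhenko}. For $t=3$, Jenssen, Park and Sarantis \cite{JPS} recently proved that almost all antichains lie in the three central levels. For arbitrary $t$, Falgas-Ravry, R\"aty and Tomon \cite{FRT} proved that
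$$\log_2 A(t,n)\leq \left(1+O\left(\frac{(\log n)^3}{n}\right)\right)\alpha(t,n),$$
which confirmed a conjecture of Moshkovitz and Shapira \cite{MS}. Thus one level accounts for nearly all the entropy, however large $t$ is. All of these results need $n$ to be large, as do the container and entropy methods behind them. This leaves a basic question: \emph{in which dimensions does a random antichain stay close to one level?}

When $n$ is fixed and $t$ grows, the faces of the cube bend a random antichain on a macroscopic scale; for $n=3$ this is the limit shape found by Cohn, Larsen and Propp \cite{CLP}. To separate that boundary effect from the intrinsic fluctuations, we confine the antichain to a band of levels, let $t$ tend to infinity, and ask whether the antichain spreads out as the band is widened. Our first theorem says that it does not, as soon as $n\geq 4$.

\begin{theorem}\label{thm:antichain}
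For every $n\geq 4$ there exist $C,c>0$ with the following property. Let $K\geq 1$, let $t$ be sufficiently large in terms of $n$ and $K$, and let $\mathbf{A}$ be a uniformly random antichain in $L(m-K)\cup\dots\cup L(m+K)$. Then for every integer $r$,
$$\E\,|\mathbf{A}\cap L(m+r)|\leq Ce^{-c|r|}\cdot\alpha(t,n).$$
\end{theorem}

\noindent The point is that $C$ and $c$ do not depend on $K$. By the count of small antichains in \cite[Theorem~2.2]{FRT}, we have $|\mathbf{A}|=\Omega(\alpha(t,n))$ with high probability. Hence a bounded number of levels carry almost all of $\mathbf{A}$, no matter how many levels are available.

\subsection{High-dimensional partitions}

Antichains are in bijection with down-sets, and a down-set of $[t]^n$ is the diagram of an $(n-1)$-dimensional partition in a box. Its boundary is a monotone surface of dimension $n-1$. The local behavior of uniformly random partitions is described by the following notion. A random down-set $\mathbf{I}$ of $\Z^n$ is \emph{locally uniform} (its law is a \emph{Gibbs measure}) if, for every finite $W\subseteq\Z^n$, conditionally on $\mathbf{I}\setminus W$ it is uniformly distributed among the down-sets which agree with it outside $W$.

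For $n=3$ these surfaces are lozenge tilings, and their fluctuations are understood through exact formulas \cite{KOS}. No such formulas are available for $n\geq 4$. Linde, Moore and Nordahl \cite{LMN} simulated the case $n=4$ of solid partitions, observed bounded fluctuations, and conjectured that the model is in a smooth phase. The general structure of the model was developed by Lammers \cite{lammers}. We prove that there is a phase with bounded fluctuations for every $n\geq 4$.

\begin{theorem}\label{thm:partitions}
For every $n\geq 4$ there exist $C,c>0$ and a locally uniform random down-set $\mathbf{I}$ of $\Z^n$, whose law is invariant under the rank-preserving translations, such that for every $x\in\Z^n$,
$$\Pp(x\in \mathbf{I})\leq Ce^{-c\rk(x)}\qquad\text{and}\qquad \Pp(x\notin \mathbf{I})\leq Ce^{c\rk(x)}.$$
\end{theorem}

\noindent The range of $n$ is best possible. For $n=2$ the surface is locally a random walk bridge. For $n=3$ there is only one ergodic Gibbs measure on lozenge tilings with the relevant slope \cite{sheffield}, and its height differences have logarithmically growing variance \cite{KOS}.

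\subsection{Lipschitz functions and 3-colorings}

Dedekind's problem has a close relative in the study of random Lipschitz functions; see for instance the two papers of Kahn \cite{kahn01,kahn02}. An integer-valued function on a graph is a \emph{homomorphism} if its values at adjacent vertices differ by exactly $1$. Random homomorphisms were introduced by Benjamini, H\"aggstr\"om and Mossel \cite{BHM}. Call a finite non-empty set $\Lambda\subseteq\Z^d$ an \emph{even domain} if every vertex in its outer vertex boundary $\partial\Lambda$ has even coordinate sum, and consider a uniformly random homomorphism on $\Lambda\cup\partial\Lambda$ that vanishes on $\partial\Lambda$.

For $d=2$ its variance is unbounded \cite{CPST} and grows logarithmically \cite{DHLRR}. Peled \cite{peled} proved that the variance is bounded when $d$ is sufficiently large. The same has been expected for all $d\geq 3$ (see \cite{CPST,peled}), and we prove that this is the case.

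\begin{theorem}\label{thm:hom}
For every $d\geq 3$ there exist $C,c>0$ such that the following holds. If $\Lambda\subseteq \Z^d$ is an even domain and $h$ is a uniformly random homomorphism on $\Lambda\cup\partial\Lambda$ vanishing on $\partial\Lambda$, then
$$\Pp(|h(v)|\geq r)\leq Ce^{-cr}\qquad\text{for all }v\in\Lambda\text{ and }r\geq 0.$$
\end{theorem}

Reducing a homomorphism modulo $3$ gives a proper $3$-coloring. The question of long-range order for this model, the zero-temperature antiferromagnetic $3$-state Potts model, goes back to Koteck\'y \cite{kotecky}. It was answered for large $d$ by Peled \cite{peled} and by Galvin, Kahn, Randall and Sorkin \cite{GKRS}. We show that in every dimension $d\geq 3$, a fixed window feels the color of an arbitrarily distant boundary.

\begin{theorem}\label{thm:colorings}
For every $d\geq 3$ there is a finite cube $B\subseteq\Z^d$ with the following property. Let $\Lambda\supseteq B$ be an even domain with connected complement. For $i\in\{0,1\}$, let $\kappa_i$ be a uniformly random proper $3$-coloring of $\Lambda\cup\partial\Lambda$ in which $\partial\Lambda$ has color $i$. Then the laws of $\kappa_0|_B$ and $\kappa_1|_B$ have total variation distance at least $3/10$.
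\end{theorem}

Finally, an integer-valued function is \emph{$M$-Lipschitz} if its values at adjacent vertices differ by at most $M$. A random $M$-Lipschitz function on $\Z^d$ is \emph{locally uniform} if, given its values outside any finite set, it is uniformly distributed among the $M$-Lipschitz extensions. Localization was known when $d$ is large in terms of $M$, by work of Peled and Spinka \cite{PS}.

\begin{theorem}\label{thm:lipschitz}
For every $d\geq 3$ there exist $C,c>0$ such that for every integer $M\geq 1$, there is a translation-invariant, locally uniform random $M$-Lipschitz function $h$ on $\Z^d$ with $\Pp(|h(0)|\geq r)\leq Ce^{-cr/M}$ for all $r\geq 0$.
\end{theorem}

\subsection{Proof outline}

Each of our models is a random height function $h$ on a $d$-dimensional lattice, with $d=n-1$ in the case of antichains. The variance of a stationary field is the total mass of its spectral measure. It therefore suffices to show that, near the origin, this measure has density $O(\|k\|^{-2})$, which is integrable precisely when $d\geq 3$. Such an estimate is called an \emph{infrared bound}. The classical one, due to Fr\"ohlich, Simon and Spencer \cite{FSS}, uses reflections in hyperplanes that pass between lattice points. It needs a special form of the interaction, which hard constraints do not have.

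Our models do have the more elementary property of reflection positivity in hyperplanes \emph{through} lattice points (see \cite{FILS}). One such reflection gives a well-known spectral representation, which compares the spectral density at different points of a line normal to the hyperplane. Aizenman and Duminil-Copin \cite{ADC} used comparisons of this kind, in both axial and diagonal directions, to refine the classical infrared bound for the Ising model. Our main observation, proved in Section \ref{sect:infrared}, is that $d$ independent, pairwise non-orthogonal reflections yield the infrared bound by themselves. The first reflection moves a small frequency $k$ away from the origin, at the cost of a factor $O(\|k\|^{-2})$. The others, at bounded cost, spread it over a region of constant volume. The spectral mass of that region is bounded because $h$ is Lipschitz.

To apply this, we need a single stationary measure which is reflection positive in all these directions. The usual periodic boundary conditions are unsuitable, because a diagonal hyperplane does not cut the standard torus in two. In Section \ref{sect:slab} we instead confine $h$ between two walls and take the highest Gibbs measure. By monotonicity it does not depend on the domains used to construct it, so a different sequence of domains may be used for each reflection. A counting argument locates its mean halfway between the walls, and log-concavity turns the variance bound into exponential tails. The five theorems are deduced in Section \ref{sect:proofs}.

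\subsection{Notation}

We write $\|\cdot\|$ for the Euclidean norm and $e_1,e_2,\dots$ for the standard basis vectors. The letters $C$ and $c$ stand for positive constants whose values may change from line to line. From Section \ref{sect:slab} onwards, they depend only on the dimension. For probability measures on a family of sets or functions, $\mu\st\mu'$ means that every bounded increasing function has at least as large an expectation under $\mu'$ as under $\mu$. A function or event is \emph{local} if it depends on finitely many coordinates.

\section{An infrared bound}\label{sect:infrared}

Let $Q$ be a lattice in $\R^d$ with basis $q_1,\dots,q_d$. Put $Q^*=\{k\in\R^d:k\cdot x\in 2\pi\Z\text{ for all }x\in Q\}$ and $\T=\R^d/Q^*$. A \emph{stationary field} is a family $(\phi(x))_{x\in Q}$ of real random variables of finite variance whose joint law is translation-invariant. Let $G(x)=\Cov(\phi(0),\phi(x))$. By Bochner's theorem, there is a finite measure $\sigma$ on $\T$, the \emph{spectral measure}, such that
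$$G(x)=\int_{\T}e^{ik\cdot x}\,d\sigma(k).$$
We also regard $\sigma$ as a $Q^*$-periodic measure on $\R^d$. The \emph{energy} of $\phi$ is
$$\mathcal{E}=\sum_{j=1}^d\E(\phi(q_j)-\phi(0))^2=\int_\T\sum_{j=1}^d|1-e^{ik\cdot q_j}|^2\,d\sigma(k).$$
The integrand satisfies
\begin{equation}\label{eq:symbol}
\sum_{j=1}^d|1-e^{ik\cdot q_j}|^2\geq c\dist(k,Q^*)^2,
\end{equation}
so for every $\varepsilon>0$,
\begin{equation}\label{eq:far}
\sigma(\{k\in\T:\dist(k,Q^*)\geq\varepsilon\})\leq C\varepsilon^{-2}\mathcal{E}.
\end{equation}

Let $\nu\neq 0$, and suppose that the reflection $\rho$ in the hyperplane $\nu^\perp$ preserves $Q$. We say that $\phi$ is \emph{reflection positive in direction $\nu$} if
\begin{equation}\label{eq:RP}
\sum_{x,y}f(x)\overline{f(y)}\,G(x-\rho y)\geq 0
\end{equation}
for every finitely supported complex function $f$ on $\{x\in Q:x\cdot\nu\geq 0\}$. The goal of this section is the following theorem.

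\begin{theorem}\label{thm:infrared}
Let $\nu_1,\dots,\nu_d$ be linearly independent vectors with pairwise positive inner products, and suppose that the reflections in $\nu_1^\perp,\dots,\nu_d^\perp$ preserve $Q$. There exist $C,r_0>0$, depending only on the vectors $q_j$ and $\nu_j$, such that the following holds. If a stationary field is reflection positive in each direction $\nu_j$, then for every Borel set $B\subseteq\{k:0<\|k\|\leq r_0\}$,
$$\sigma(B)\leq C\mathcal{E}\int_B\frac{dk}{\|k\|^2}.$$
\end{theorem}

\subsection{One reflection}

Let $\nu$ and $\rho$ be as in \eqref{eq:RP}. The orthogonal projection of $x\in Q$ to the line $\R\nu$ is $(x-\rho x)/2$. Hence these projections form a lattice $\Z\beta$, where $\beta$ is a positive multiple of $\nu$ and $2\beta\in Q$.

\begin{lemma}\label{lemma:one}
Let $\phi$ be reflection positive in direction $\nu$. Let $\varepsilon>0$, and let $B\subseteq\R^d$ be a Borel set on which $|\sin(k\cdot\beta)|\geq\varepsilon$. Then for every $w\in\R\nu$,
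$$\sigma(B)\leq 4\varepsilon^{-2}\,\sigma(B+w).$$
\end{lemma}

\begin{proof}
We first pass to a lattice that splits as a product. Let $Q_0$ be the projection of $Q$ to $\nu^\perp$, and put $\widetilde Q=Q_0\oplus\Z\beta$. Then $Q\subseteq\widetilde Q\subseteq\frac12Q$, so $Q$ has finite index $N$ in $\widetilde Q$. Extend $G$ by zero to $\widetilde Q$, and let $\widetilde\T=\R^d/\widetilde Q^*$. Since $\sigma$ is $Q^*$-periodic, orthogonality of characters gives
$$G(x)=\frac1N\int_{\widetilde\T}e^{ik\cdot x}\,d\sigma(k)\qquad\text{for all }x\in\widetilde Q.$$
Inequality \eqref{eq:RP} remains true on $\widetilde Q$. Indeed, $y-\rho y\in 2\Z\beta\subseteq Q$ for $y\in\widetilde Q$, so only pairs $x,y$ from the same coset of $Q$ contribute. By the definition of $\beta$, each coset has a representative in $\nu^\perp$. Subtracting it from $x$ and $y$ changes neither $x-\rho y$ nor the half-space. Thus each coset makes a non-negative contribution.

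Write $\widetilde\T=\T_0\times(\R/2\pi\Z)$, where $\T_0$ is the torus dual to $Q_0$ and the second coordinate is $\vartheta=k\cdot\beta$. Translation by $w$ fixes the first coordinate and adds $u=w\cdot\beta$ to the second. Take a finitely supported $g:Q_0\to\mathbb{C}$, put $\hat g(k)=\sum_xg(x)e^{ik\cdot x}$, and let $\sigma_g$ be the image of the measure $N^{-1}|\hat g|^2\sigma$ on $\widetilde\T$ under $k\mapsto\vartheta$. The Fourier coefficients of $\sigma_g$ are
$$c_j=\int e^{ij\vartheta}\,d\sigma_g(\vartheta)=\sum_{x,y\in Q_0}g(x)\overline{g(y)}\,G(x-y+j\beta).$$
Applying \eqref{eq:RP} to $f(x+j\beta)=a_jg(x)$, we get $\sum_{j,l\geq 0}a_j\overline{a_l}\,c_{j+l}\geq 0$ for every finitely supported complex sequence $(a_j)_{j\geq 0}$. By Hamburger's moment theorem, there is a finite positive measure $\tau$ on $\R$ with $c_j=\int z^j\,d\tau(z)$ for all $j\geq 0$. It is supported on $[-1,1]$ because $|c_j|\leq c_0$. As $c_{-j}=\overline{c_j}$, we have $c_j=\int z^{|j|}\,d\tau(z)$ for all $j\in\Z$.

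Comparing Fourier coefficients, we see that $\sigma_g$ is the sum of an atom of mass $\tau(\{1\})$ at $0$, an atom of mass $\tau(\{-1\})$ at $\pi$, and the measure with density
$$\psi(\vartheta)=\frac1{2\pi}\int_{(-1,1)}\frac{1-z^2}{|e^{i\vartheta}-z|^2}\,d\tau(z).$$
For $z\in(-1,1)$ we have $\sin^2\vartheta\leq|e^{i\vartheta}-z|^2\leq 4$. Hence $\psi(\vartheta)\sin^2\vartheta\leq4\psi(\vartheta+u)$, and so
$$\sigma_g(J)\leq4\varepsilon^{-2}\sigma_g(J+u)\qquad\text{for every Borel set }J\subseteq J_\varepsilon:=\{\vartheta:|\sin\vartheta|\geq\varepsilon\}.$$

Every non-negative continuous function on $\T_0$ is a uniform limit of functions $|\hat g|^2$, by the Stone--Weierstrass theorem applied to its square root. Therefore $\sigma(B_0\times J)\leq4\varepsilon^{-2}\sigma(B_0\times(J+u))$ for all Borel sets $B_0\subseteq\T_0$ and $J\subseteq J_\varepsilon$. By the monotone class theorem, the required inequality holds for all Borel subsets of $\T_0\times J_\varepsilon$. It follows for subsets of $\R^d$ by cutting them into countably many pieces which project injectively to $\widetilde\T$.
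\end{proof}

\subsection{Proof of Theorem \ref{thm:infrared}}

\begin{proof}[Proof of Theorem \ref{thm:infrared}]
We may assume that the $\nu_j$ are unit vectors. Let $\beta_j$ be the multiple of $\nu_j$ from Lemma \ref{lemma:one}, and put $\gamma=\min_{j,l}\nu_j\cdot\nu_l\in(0,1]$. Choose $\delta>0$ so small that $R=(2d+1)\delta$ satisfies $R\|\beta_j\|\leq\pi/2$ for all $j$, and is less than half the length of a shortest non-zero vector of $Q^*$. Set $r_0=\gamma\delta/2$.

As the $\nu_j$ form a basis, $\max_j|k\cdot\nu_j|\geq c\|k\|$ for all $k$. After splitting $B$ into countably many pieces and relabeling the $\nu_j$, we may therefore assume that for some $r>0$,
$$r\leq\|k\|\leq 2r\quad\text{and}\quad|k\cdot\nu_1|\geq cr\qquad\text{for all }k\in B.$$
Given $s\in[\delta,2\delta]^d$, define $B_0=B$ and $B_j=B+s_1\nu_1+\dots+s_j\nu_j$ for $j=1,\dots,d$. All these sets lie in the ball of radius $R$, where $|\sin(k\cdot\beta_l)|\geq c|k\cdot\nu_l|$ for every $l$. If $j\geq 1$ and $k\in B_j$, then positivity of the inner products gives
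$$k\cdot\nu_l\geq\gamma\delta-r_0=r_0\qquad\text{for every }l.$$
Thus Lemma \ref{lemma:one}, in direction $\nu_1$, gives $\sigma(B_0)\leq Cr^{-2}\sigma(B_1)$. In direction $\nu_{j+1}$, it gives $\sigma(B_j)\leq C\sigma(B_{j+1})$ for $1\leq j<d$. Consequently,
$$\sigma(B)\leq Cr^{-2}\,\sigma(B+s_1\nu_1+\dots+s_d\nu_d).$$
The set on the right lies in $\Omega=\{k:r_0\leq\|k\|\leq R\}$, and $\sigma(\Omega)\leq C\mathcal{E}$ by \eqref{eq:far}. Integrating over $s\in[\delta,2\delta]^d$ and using Fubini's theorem, we obtain
$$\delta^d\sigma(B)\leq Cr^{-2}\int_\Omega\vol\Big\{s\in\R^d:k-\sum_js_j\nu_j\in B\Big\}\,d\sigma(k)\leq Cr^{-2}\vol(B)\,\mathcal{E}.$$
Since $\|k\|\leq 2r$ on $B$, this proves the theorem.
\end{proof}

\begin{corollary}\label{cor:variance}
In the setting of Theorem \ref{thm:infrared}, suppose that $d\geq 3$ and $\limsup_{x\to\infty}G(x)\leq 0$. Let $F\subseteq Q$ be finite and non-empty, with $|F\triangle(F+q_j)|\leq\eta|F|$ for all $j$. Then
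$$\Var\bigg(\frac1{|F|}\sum_{x\in F}\phi(x)\bigg)\leq C\eta^{1/2}\mathcal{E}.$$
In particular, $\Var\phi(0)\leq C\mathcal{E}$.
\end{corollary}

\begin{proof}
Put $\hat F(k)=|F|^{-1}\sum_{x\in F}e^{ik\cdot x}$. The variance in question is
$$\frac{1}{|F|^{2}}\sum_{x,y\in F}G(x-y)=\int_\T|\hat F|^2\,d\sigma.$$
The right-hand side is at least $\sigma(\{0\})$, while the left-hand side is at most $o(1)$ as $|F|\to\infty$. Hence $\sigma(\{0\})=0$.

Next, $|1-e^{ik\cdot q_j}|\,|\hat F(k)|\leq\eta$ for every $j$. Together with \eqref{eq:symbol} and $|\hat F|\leq 1$, this gives $|\hat F(k)|^2\leq|\hat F(k)|^{1/2}\leq C\eta^{1/2}\dist(k,Q^*)^{-1/2}$. As $\|k\|^{-5/2}$ is integrable near the origin when $d\geq 3$, Theorem \ref{thm:infrared} and \eqref{eq:far} show that $\int_\T\dist(k,Q^*)^{-1/2}\,d\sigma\leq C\mathcal{E}$. This proves the first assertion. For the second, take $F=\{0\}$ and $\eta=2$.
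\end{proof}

\section{Random down-sets in a slab}\label{sect:slab}

\subsection{Height functions and down-sets}\label{sect:models}

We treat our three models together. Each is specified by a lattice $V$ in a $d$-dimensional Euclidean space, a finite set $S\subseteq V$, positive integers $p$ and $M$, and a group homomorphism $\chi:V\to\Z/p\Z$ with $\chi(s)\equiv M$ for all $s\in S$.
\begin{itemize}
\item[(a)] \emph{Monotone surfaces.} Let $d=n-1$, and let $x\mapsto\bar x$ be the orthogonal projection of $\R^n$ to $(1,\dots,1)^\perp$. Take $V=\{\bar x:x\in\Z^n\}$, $S=\{\bar e_1,\dots,\bar e_n\}$, $p=n$, $M=1$ and $\chi(\bar x)\equiv\rk(x)$.
\item[(b)] \emph{Homomorphisms.} Take $V=\Z^d$, $S=\{\pm e_1,\dots,\pm e_d\}$, $p=2$, $M=1$ and $\chi(v)\equiv\rk(v)$.
\item[(c)] \emph{$M$-Lipschitz functions.} Take $V=\Z^d$, $S=\{\pm e_1,\dots,\pm e_d\}$, $p=1$ and any $M$.
\end{itemize}
A \emph{height function} is a function $h:V\to\Z$ such that
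$$h(v)\equiv\chi(v)\pmod p\qquad\text{and}\qquad h(v+s)\leq h(v)+M\qquad\text{for all }v\in V,\ s\in S.$$
Height functions are closed under pointwise maxima and minima, and under adding multiples of $p$. Every element of $V$ is a sum of elements of $S$, so
\begin{equation}\label{eq:lip}
|h(u)-h(v)|\leq CM\|u-v\|.
\end{equation}

Let $P=\{(v,j)\in V\times\Z:j\equiv\chi(v)\}$, which is a group. Call $(0,p)$ and the elements $(s,M)$ with $s\in S$ the \emph{generators}, and write $x\preceq y$ if $y-x$ is a (possibly empty) sum of generators. The \emph{level} $P_j$ consists of the elements with second coordinate $j$, and the \emph{column} of $v$ consists of those with first coordinate $v$. The lattice $Q=\ker\chi$ acts on $P$ by translations, transitively on each level. In each model some generator lies in $P_1$.

The map $h\mapsto\{(v,j)\in P:j\leq h(v)\}$ is a bijection between height functions and the down-sets of $P$ that meet every column in a non-empty proper subset. We identify the two. In model (a), the map $x\mapsto(\bar x,\rk(x))$ is an order isomorphism from $\Z^n$ to $P$.

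For $a\leq b$, the \emph{slab} $P[a,b]$ is the subposet $P_a\cup\dots\cup P_b$. Each of its elements is comparable to finitely many others in the slab. We regard a down-set of $P[a,b]$ as a down-set of $P$ by adding all levels below $a$. In this way the down-sets of $P[a,b]$ correspond to the height functions with $a-p\leq h\leq b$.

\subsection{The highest and lowest measures}

We use three classical inequalities for a finite distributive lattice. In the first two, the weights are non-negative and are normalized to give probability measures.
\begin{itemize}
\item \emph{The FKG inequality} \cite{FKG}. If $w(x)w(y)\leq w(x\wedge y)w(x\vee y)$ for all $x,y$, then increasing functions are non-negatively correlated under $w$.
\item \emph{Holley's inequality} \cite{holley}. If $w(x)w'(y)\leq w(x\wedge y)w'(x\vee y)$ for all $x,y$, then $w\st w'$.
\item \emph{Daykin's inequality.} For any two subsets $\mathcal{A},\mathcal{B}$ of the lattice, $|\mathcal{A}||\mathcal{B}|\leq|\mathcal{A}\wedge\mathcal{B}||\mathcal{A}\vee\mathcal{B}|$, where $\mathcal{A}\wedge\mathcal{B}$ and $\mathcal{A}\vee\mathcal{B}$ are the sets of pairwise meets and joins.
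\end{itemize}
All three follow from the four functions theorem \cite{AD}.

Fix a slab $\Sigma=P[a,b]$ and a parameter $\lambda\in(0,1]$. For a finite set $X\subseteq\Sigma$, let $\Pp_X$ be the law of a random down-set $J$ of the poset $X$, chosen with probability proportional to $\lambda^{|J\cap P_b|}$. Let $Z_\lambda(X)$ be the sum of these weights. We always take $\lambda=1$, except in the proof of Lemma \ref{lemma:shift}.

\begin{lemma}\label{lemma:monotone}
Let $U$ be an up-set and $D$ a down-set of $X$, and let $J$ have law $\Pp_X$. Then the law of $J\cap U$ is stochastically dominated by $\Pp_U$, and the law of $J\cap D$ stochastically dominates $\Pp_D$.
\end{lemma}

\begin{proof}
Conditionally on the increasing event $X\setminus U\subseteq J$, the law of $J\cap U$ is $\Pp_U$. Conditionally on the decreasing event $J\subseteq D$, the law of $J$ is $\Pp_D$. Now apply the FKG inequality.
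\end{proof}

Let $U$ increase to $\Sigma$ through finite up-sets of $\Sigma$. By Lemma \ref{lemma:monotone}, the $\Pp_U$-probability of any increasing local event decreases. Hence $\Pp_U$ converges to a measure $\mu^+$ on the down-sets $I$ of $\Sigma$, and the limit does not depend on the chosen sequence. Similarly, $\Pp_D$ increases to a limit $\mu^-$ as $D$ increases to $\Sigma$ through finite down-sets. When $\lambda=1$ and we want to show the slab, we write $\mu^\pm_{a,b}$.

Both measures are invariant under $Q$, and taking $X=U\cup D$ in Lemma \ref{lemma:monotone} shows that $\mu^-\st\mu^+$. Both also have the following \emph{Gibbs property}. For finite $W\subseteq\Sigma$, conditionally on $I\setminus W$, the set $I$ is distributed over the down-sets which agree with it outside $W$, with probabilities proportional to $\lambda^{|I\cap W\cap P_b|}$. Indeed, this conditional law depends only on the finitely many elements of $\Sigma$ comparable to an element of $W$, and it is correct under $\Pp_X$ as soon as $X$ contains all of them.

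\subsection{The mean height}

The next lemma shows that $\mu^+$ and $\mu^-$ are at most one level apart. Its proof adapts the uniqueness argument of Lebowitz and Martin-L\"of \cite{LML}.

\begin{lemma}\label{lemma:shift}
As measures on down-sets of $P$, we have $\mu^+_{a,b}\st\mu^-_{a+1,b+1}$.
\end{lemma}

\begin{proof}
Let $\Sigma=P[a,b+1]$, and let $\mu^\pm_\lambda$ be its two limit measures with weight $\lambda$ on the top level $P_{b+1}$. For $x\in P_{b+1}$, put $\theta^\pm(\lambda)=\mu^\pm_\lambda(x\in I)$. This does not depend on $x$, and $\theta^+\geq\theta^-$.

We first find $\lambda$ with $\theta^+(\lambda)=\theta^-(\lambda)$. Let $X_R=\{(v,j)\in\Sigma:\|v\|\leq R\}$, and let $U_R$ and $D_R$ be the up-set and the down-set of $\Sigma$ generated by $X_R$. With implied constants depending on $\Sigma$, we have $|U_R\triangle D_R|=O(R^{d-1})$ and $N_R:=|X_R\cap P_{b+1}|=\Omega(R^d)$. Passing to maximal elements, we can write $Z_\lambda(X)$ as the sum of $\lambda^{|A\cap P_{b+1}|}$ over the antichains $A\subseteq X$. Thus adding an element to $X$ multiplies $Z_\lambda(X)$ by a factor between $1$ and $2$, and
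$$\log Z_\lambda(U_R)-\log Z_\lambda(D_R)=O(R^{d-1})\qquad\text{uniformly in }\lambda\in(0,1].$$
On the other hand, $\lambda\frac{d}{d\lambda}\log Z_\lambda(X)$ is the $\Pp_X$-expectation of $|J\cap P_{b+1}|$. By monotonicity, this is at least $N_R\theta^+(\lambda)$ for $X=U_R$, and at most $N_R\theta^-(\lambda)$ for $X=D_R$. Therefore
$$N_R\int_{1/2}^1\big(\theta^+(\lambda)-\theta^-(\lambda)\big)\frac{d\lambda}{\lambda}=O(R^{d-1}).$$
Letting $R\to\infty$, we obtain some $\lambda\in[1/2,1]$ with $\theta^+(\lambda)=\theta^-(\lambda)$. Fix this $\lambda$.

We claim that $\mu_\lambda^+=\mu_\lambda^-$. By Strassen's theorem, we can couple samples $I^\pm$ of these measures so that $I^-\subseteq I^+$. Suppose that some $y$ lies in $I^+\setminus I^-$ with positive probability. Then $y\notin P_{b+1}$, and we can choose $x\in P_{b+1}$ with $y\prec x$. Put $W=\{z\in\Sigma:z\preceq x\}\setminus\{y\}$, and let $g(I)$ be the conditional probability of $x\in I$ given $I\setminus W$, as specified by the Gibbs property. The function $g$ is increasing, by Holley's inequality. If $y\notin I$, then $g(I)=0$. If $y\in I$, then $I\cup W$ is a down-set containing $x$, so $g(I)>0$. Hence
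$$\theta^+(\lambda)=\E g(I^+)>\E g(I^-)=\theta^-(\lambda),$$
a contradiction.

To finish, observe that
$$\mu^+_{a,b}\st\mu^+_\lambda=\mu^-_\lambda\st\mu^-_{a,b+1}\st\mu^-_{a+1,b+1}.$$
The first inequality follows from Lemma \ref{lemma:monotone}, with $X$ a large finite up-set of $\Sigma$ and $D=X\cap P[a,b]$. The second follows from the FKG inequality, as $\lambda^{|J\cap P_{b+1}|}$ is decreasing in $J$. The third follows from Lemma \ref{lemma:monotone}, with $X$ a large finite down-set of $\Sigma$ and $U=X\cap P[a+1,b+1]$.
\end{proof}

The expectation of $h(v)$ under $\mu^\pm_{a,b}$ depends only on the coset $v+Q$. Let $H^\pm_{a,b}$ be its average over the $p$ cosets.

\begin{corollary}\label{cor:mean}
We have $0\leq H^+_{a,b}-\frac{a+b-p}{2}\leq\frac12$.
\end{corollary}

\begin{proof}
Translation by an element of $P_1$ gives $H^\pm_{a+1,b+1}=H^\pm_{a,b}+1$. Hence $0\leq H^+_{a,b}-H^-_{a,b}\leq 1$ by Lemma \ref{lemma:shift}. The map $I\mapsto\{-x:x\in P\setminus I\}$ sends $\mu^+_{a,b}$ to $\mu^-_{-b,-a}$, and it replaces $h$ with $v\mapsto-h(-v)-p$. Therefore
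$$-H^+_{a,b}-p=H^-_{-b,-a}=H^-_{a,b}-(a+b),$$
that is, $H^+_{a,b}+H^-_{a,b}=a+b-p$. The corollary follows.
\end{proof}

\subsection{Reflection positivity and fluctuations}

In model (a), let $\nu_1,\dots,\nu_d$ be the vectors $e_1-e_2,\dots,e_1-e_n$. In models (b) and (c), let them be $e_1,\,e_1+e_2,\dots,e_1+e_d$. In each case they are linearly independent and have pairwise positive inner products. If $\nu$ is one of them, then the reflection $\rho$ in $\nu^\perp$ permutes $S$, and so it preserves $V$, $\chi$ and $Q$. Moreover, $v\cdot\nu$ is an integer for $v\in V$, and $|s\cdot\nu|\leq 1$ for $s\in S$. Consequently, \emph{$v$ and $v+s$ never lie strictly on opposite sides of $\nu^\perp$}.

For a finite up-set $U$ of $\Sigma=P[a,b]$, we complete a sample $J$ of $\Pp_U$ to the down-set $J\cup(\Sigma\setminus U)$. Then $\Pp_U$ is the uniform measure on the finite set
$$\mathcal{H}_U=\{\text{height functions }h\text{ with }h_U\leq h\leq b\},$$
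where $h_U$ is the height function of $\Sigma\setminus U$.

\begin{lemma}\label{lemma:RP}
Under $\mu^+_{a,b}$, the stationary field $(h(x))_{x\in Q}$ is reflection positive in each of the directions $\nu_1,\dots,\nu_d$. Its energy is at most $CM^2$, and its covariance satisfies $\limsup_{x\to\infty}G(x)\leq 0$.
\end{lemma}

\begin{proof}
Let $\nu$ be one of the directions. The reflection $\rho$ acts on $\Sigma$ as an order automorphism, so $\Sigma$ is exhausted by $\rho$-invariant finite up-sets $U$. Each constraint defining $\mathcal{H}_U$ involves a single vertex or a pair $v,v+s$. Hence, conditionally on the values of $h$ on $V\cap\nu^\perp$, the restrictions of $h$ and $h\circ\rho$ to the half-space $\{v:v\cdot\nu\geq 0\}$ are independent and identically distributed under $\Pp_U$. For a complex local function $F$ of the values in this half-space, we get
$$\E\big[F(h)\overline{F(h\circ\rho)}\big]=\E\Big|\E\big[F(h)\ \big|\ h|_{V\cap\nu^\perp}\big]\Big|^2\geq 0.$$
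The left-hand side converges as $U$ increases to $\Sigma$, so it is non-negative under $\mu^+_{a,b}$ as well. Taking $F(h)=\sum_xf(x)(h(x)-\xi)$, where $\xi$ is the $\mu^+_{a,b}$-expectation of $h(0)$, gives \eqref{eq:RP}.

The bound on the energy follows from \eqref{eq:lip}. For the last assertion, put $Y(x)=h(x)-a+p$, which is non-negative and increasing. Let $U$ be a finite up-set of $\Sigma$ containing the part of the column of $0$ in $\Sigma$. If $x\in Q$ is far from the origin, then the up-sets $U$ and $U+x$ are disjoint, so there are no comparabilities between them and $\Pp_{U\cup(U+x)}$ is a product measure. By Lemma \ref{lemma:monotone},
$$\E_{\mu^+}[Y(0)Y(x)]\leq\big(\E_{\Pp_U}Y(0)\big)^2.$$
Let $x\to\infty$, and then let $U$ increase to $\Sigma$.
\end{proof}

We also need the log-concavity of the height at one vertex. This is well known \cite{DDP,sheffield}, and we include a short proof.

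\begin{lemma}\label{lemma:logconcave}
Fix $v\in V$, and put $w_j=\mu^+_{a,b}(h(v)=j)$. If $i\equiv j\equiv\chi(v)\pmod p$ and $i<j$, then $w_iw_j\leq w_{i+p}w_{j-p}$.
\end{lemma}

\begin{proof}
It is enough to prove this for $\Pp_U$. Let $\mathcal{A}_j=\{h\in\mathcal{H}_U:h(v)=j\}$. If $f\in\mathcal{A}_i$ and $g\in\mathcal{A}_j$, then
$$(f+p)\wedge g\in\mathcal{A}_{i+p}\qquad\text{and}\qquad\big((f+p)\vee g\big)-p=f\vee(g-p)\in\mathcal{A}_{j-p}.$$
Daykin's inequality, applied to $\{f+p:f\in\mathcal{A}_i\}$ and $\mathcal{A}_j$ in the finite lattice that they generate, gives $|\mathcal{A}_i||\mathcal{A}_j|\leq|\mathcal{A}_{i+p}||\mathcal{A}_{j-p}|$.
\end{proof}

We can now prove the estimate from which all our results follow.

\begin{theorem}\label{thm:slab}
Let $d\geq 3$. In each of the models (a), (b) and (c), for all $a\leq b$, $v\in V$ and $r\geq 0$,
$$\mu^\pm_{a,b}\Big(\Big|h(v)-\frac{a+b}2\Big|\geq r\Big)\leq Ce^{-cr/M},$$
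where $C,c>0$ depend only on $d$.
\end{theorem}

\begin{proof}
By the symmetry used in Corollary \ref{cor:mean}, it is enough to consider $\mu^+_{a,b}$. After a translation of $P$, we may assume that $v=0$. Corollary \ref{cor:mean} and \eqref{eq:lip} show that the mean of $h(0)$ is within $CM$ of $(a+b)/2$. Lemma \ref{lemma:RP} and Corollary \ref{cor:variance} give $\Var h(0)\leq CM^2$.

By Lemma \ref{lemma:logconcave}, the law of $h(0)$ is a log-concave sequence on $p\Z$ with no internal zeros. Hence so is its tail $T(j)=\mu^+_{a,b}(h(0)\geq j)$. By Chebyshev's inequality, there are $j_0<j_1$ in $p\Z$, both within $CM$ of $(a+b)/2$, such that $T(j_0)\geq 3/4$ and $T(j_1)\leq 1/4$. Log-concavity then gives $T(j_0+l(j_1-j_0))\leq 3^{-l}$ for every positive integer $l$. The lower tail is bounded in the same way.
\end{proof}

\section{Proofs of the main theorems}\label{sect:proofs}

\subsection{Antichains, partitions and Lipschitz functions}

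\begin{proof}[Proof of Theorem \ref{thm:antichain}]
We use model (a), so that $P=\Z^n$ and $d=n-1\geq 3$. Let $\Sigma=P[m-K,m+K]$ and $X=[t]^n\cap\Sigma$. Then $\mathbf{A}$ is the set of maximal elements of a down-set $J$ with law $\Pp_X$. We may assume that $|r|\leq K$. Put $\varepsilon=e^{-cK}$, with $c$ from Theorem \ref{thm:slab}.

For each $x\in\Sigma$, there are a finite up-set $U$ and a finite down-set $D$ of $\Sigma$, both containing $x$, such that $\Pp_U(x\in J)$ and $\Pp_D(x\in J)$ are within $\varepsilon$ of $\mu^+(x\in I)$ and $\mu^-(x\in I)$, respectively. Up to translation there are only $2K+1$ pairs $(\Sigma,x)$, so we can take $U$ and $D$ within distance $R=R(n,K)$ of $x$. If all coordinates of $x$ lie in $[R,t-1-R]$, then $U\cup D\subseteq X$, and Lemma \ref{lemma:monotone} gives
$$\mu^-(x\in I)-\varepsilon\leq\Pp_X(x\in J)\leq\mu^+(x\in I)+\varepsilon.$$

Now let $x\in L(m+r)$ have all its coordinates in $[R,t-2-R]$. If $r\geq 0$, we use that $x\in\mathbf{A}$ implies $x\in J$. If $r<0$, we use that $x\in\mathbf{A}$ implies $x+e_1\notin J$. In both cases, Theorem \ref{thm:slab} yields
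$$\Pp(x\in\mathbf{A})\leq Ce^{-c|r|}+\varepsilon.$$
There are at most $\alpha(t,n)$ such elements $x$. The number of other elements of $L(m+r)$ is at most $2n(R+2)t^{n-2}$. Since $\alpha(t,n)\geq t^{n-1}/n$, this is at most $\varepsilon\,\alpha(t,n)$ for large $t$. As $\varepsilon\leq e^{-c|r|}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:partitions} and \ref{thm:lipschitz}]
Use model (a) or (c), respectively. Regard the measures $\mu^+_{-K,K}$ as measures on the compact space $\{0,1\}^P$, and let $\mu$ be a subsequential limit as $K\to\infty$. Then $\mu$ is $Q$-invariant and supported on down-sets. By Theorem \ref{thm:slab}, for $x\in P_j$ we have
$$\mu(x\in I)\leq Ce^{-cj/M}\qquad\text{and}\qquad\mu(x\notin I)\leq Ce^{cj/M}.$$
In particular, $I$ almost surely corresponds to a height function $h$, and the stated tail bounds hold.

Let $W\subseteq P$ be finite. Whether a change of a down-set inside $W$ produces a down-set depends only on $W$ and on the finitely many elements which differ from an element of $W$ by a generator. For large $K$ all of these lie in $P[-K,K]$, so the Gibbs property passes to $\mu$. This proves Theorem \ref{thm:partitions}.

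In model (c), let $\Lambda\subseteq\Z^d$ be finite, and take $W=\Lambda\times\{-R,\dots,R\}$. On the event that all $M$-Lipschitz extensions of $h|_{\Z^d\setminus\Lambda}$ have absolute value less than $R$ on $\Lambda$, conditioning on $I\setminus W$ is the same as conditioning on $h|_{\Z^d\setminus\Lambda}$. Letting $R\to\infty$ shows that $h$ is locally uniform.
\end{proof}

\subsection{Zero boundary values}

For the rest of this section we use model (b). Write $\mu_K=\mu^+_{2-K,K}$, which is a measure on homomorphisms with $|h|\leq K$. For an even domain $\Lambda$, let $\Pp^0_\Lambda$ be the law of the random homomorphism in Theorem \ref{thm:hom}. We compare the two measures using the FKG inequality for $|h|$, an idea due to Benjamini, H\"aggstr\"om and Mossel \cite{BHM}; see also \cite{CPST}.

\begin{lemma}\label{lemma:zero}
Let $\Lambda$ be an even domain and $K\geq|\Lambda|+1$. For all $u,v\in\Lambda$ and $r\geq 0$,
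$$\Pp^0_\Lambda(|h(v)|\geq r)\leq\mu_K(|h(v)|\geq r)\qquad\text{and}\qquad\E^0_\Lambda[h(u)h(v)]\leq\E_{\mu_K}[h(u)h(v)].$$
\end{lemma}

\begin{proof}
Let $h_{\max}$ be the height function with values in $\{K-1,K\}$. For a large cube $\Delta$, let $h$ be uniform among the height functions with $|h|\leq K$ which equal $h_{\max}$ outside $\Delta$. This is the measure $\Pp_U$, where $U$ is the largest up-set of the slab contained in the columns of $\Delta$. It therefore converges to $\mu_K$ as $\Delta$ increases to $\Z^d$.

The function $g=|h|$ ranges over the distributive lattice of height functions with $0\leq g\leq K$ which equal $h_{\max}$ outside $\Delta$. Given $g$, the sign of $h$ is constant on each component of $\{g>0\}$. It is positive on the unique infinite component, and arbitrary on the others. Thus $g$ has probability proportional to $2^{N(g)}$, where $N(g)$ is the number of finite components of $\{g>0\}$.

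Let $\omega(g)$ be the set of edges of $\Z^d$ at whose even endpoint $g$ is positive. Since $g$ can vanish only at even vertices, the number of components of the graph $(\Z^d,\omega(g))$ is $N(g)+1+|g^{-1}(0)|$. We have $\omega(g\vee g')=\omega(g)\cup\omega(g')$ and $\omega(g\wedge g')=\omega(g)\cap\omega(g')$. After contracting the outside of $\Delta$ to one vertex, the graph is finite, and its number of components is a supermodular function of the edge set. As $|g^{-1}(0)|$ is modular, we conclude that
$$N(g\vee g')+N(g\wedge g')\geq N(g)+N(g').$$
So the FKG inequality applies to $g$.

The event that $g=0$ on $\partial\Lambda$ is decreasing. For large $\Delta$ it has positive probability, as the function $\min(h_{\max},\dist(\cdot,\partial\Lambda))$ shows, where we use the graph distance. Conditionally on this event, $h|_\Lambda$ has law $\Pp^0_\Lambda$, because the restriction $|h|\leq K$ is then automatic on $\Lambda$. Both the indicator of $g(v)\geq r$ and
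$$\E[h(u)h(v)\mid g]=g(u)g(v)\cdot\mathbf{1}\{u\text{ and }v\text{ lie in the same component of }\{g>0\}\}$$
are increasing functions of $g$. Hence the conditioning does not increase their expectations. Letting $\Delta$ increase to $\Z^d$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hom}]
Combine the first inequality of Lemma \ref{lemma:zero} with Theorem \ref{thm:slab}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:colorings}]
Take the colors to be the elements of $\Z/3\Z$. Along each edge, a proper coloring changes by $+1$ or $-1$. The four changes around a unit square have a sum which is even, divisible by $3$, and at most $4$ in absolute value, so they cancel. Hence a proper coloring of $\Z^d$, or of a cube, is the reduction modulo $3$ of a homomorphism, which is unique up to adding a multiple of $3$.

Extend $\kappa_0$ to $\Z^d$ by giving color $0$ to the even vertices and color $1$ to the odd vertices outside $\Lambda$. Since the complement of $\Lambda$ is connected, exactly one lift of this coloring vanishes on $\partial\Lambda$. Thus $\kappa_0$ is the reduction of a homomorphism $h$ with law $\Pp^0_\Lambda$. Also, $\kappa_1$ has the same law as $\kappa_0+1$.

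Let $B=\{1,\dots,2\ell\}^d$, and let $h_B$ be the average of $h$ over $B$. Half of the vertices of $B$ are even, so Corollary \ref{cor:mean} gives $0\leq\E_{\mu_K}h_B\leq 1/2$. By Lemma \ref{lemma:RP} and Corollary \ref{cor:variance}, the average of $h$ over the even vertices of $B$ has variance at most $C\ell^{-1/2}$ under $\mu_K$. After a translation of the slab, the same holds for the odd vertices. Summing the second inequality of Lemma \ref{lemma:zero} over $u,v\in B$, we get
$$\E^0_\Lambda h_B^2\leq\E_{\mu_K}h_B^2\leq\frac14+C\ell^{-1/2}\leq 0.27,$$
provided that $\ell=\ell(d)$ is large enough.

For a proper coloring $\kappa$ of $B$ with lift $h$, put $\Phi(\kappa)=\exp(2\pi ih_B/3)$. This does not depend on the lift, and $\Phi(\kappa+1)=e^{2\pi i/3}\Phi(\kappa)$. By the symmetry $h\mapsto-h$ of $\Pp^0_\Lambda$, the expectation of $\Phi(\kappa_0|_B)$ is real, and
$$\E\,\Phi(\kappa_0|_B)=\E^0_\Lambda\cos\frac{2\pi h_B}{3}\geq 1-\frac{2\pi^2}{9}\cdot 0.27>0.4.$$
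It follows that $\E\operatorname{Re}\Phi(\kappa_1|_B)<-0.2$. As $\operatorname{Re}\Phi$ takes values in $[-1,1]$, the total variation distance is at least $0.3$.
\end{proof}

\section{Concluding remarks}

The constants in Theorem \ref{thm:lipschitz} do not depend on $M$, so the theorem has a real-valued counterpart. It concerns the \emph{hammock potential} of Brascamp, Lieb and Lebowitz \cite{BLL}, which is not covered by the localization theorems of Magazinov and Peled \cite{MP} or Sellke \cite{sellke}.

\begin{claim}
For every $d\geq 3$ there is a translation-invariant random $1$-Lipschitz function $f:\Z^d\to\R$ with $\Pp(|f(0)|\geq r)\leq Ce^{-cr}$ such that, given its values outside any finite set, $f$ is distributed according to normalized Lebesgue measure on the polytope of $1$-Lipschitz extensions.
\end{claim}

\begin{proof}
Let $f$ be a subsequential limit in law of $h/M$ as $M\to\infty$, with $h$ from Theorem \ref{thm:lipschitz}. Given the values at the neighbors of $v$, the value $h(v)/M$ is uniform on the multiples of $1/M$ in an interval. The probability that this interval is longer than $\delta$ while $h(v)/M$ is within $\varepsilon$ of its upper end is at most $(\varepsilon M+1)/(\delta M)$. So in the limit, almost surely, $f(v)$ is at the upper end of its interval only if the interval is a point. In other words, if $f(v)=f(u)+1$ for some neighbor $u$, then $f(w)=f(v)+1$ for some neighbor $w$. Any edge with increment $1$ would therefore start an infinite path along which $f$ grows at unit speed. The tail bound and the Borel--Cantelli lemma exclude this.

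Hence all increments are almost surely less than $1$ in absolute value, and the polytope of extensions has non-empty interior. Near such boundary values, the uniform measure on the points of the polytope with coordinates in $M^{-1}\Z$ converges weakly to normalized Lebesgue measure, locally uniformly in the boundary values. The conditional distributions therefore pass to the limit.
\end{proof}

Several questions remain open. Our argument needs reflection symmetry, so for partitions it applies only to surfaces parallel to the levels. A uniformly random antichain in the whole of $[t]^n$ also contains regions with other slopes. We do not prove that its height at the center of the cube has bounded variance for every $n\geq 4$, although the simulations in \cite{LMN} suggest this. Likewise, our passage to zero boundary values uses the FKG inequality for $|h|$, and it does not cover $M$-Lipschitz functions with $M\geq 2$. Finally, it would be interesting to know whether covariances in the integer-valued models decay exponentially for every $d\geq 3$, and whether the cube $B$ in Theorem \ref{thm:colorings} can be replaced by a single vertex, with some positive constant in place of $3/10$.

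\end{document}
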